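\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\SS{\mathbb S}
\def\T{\mathcal T}
\def\pt{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Free boundary minimal surfaces of every topological type]{Free boundary minimal surfaces of every topological type in geodesic balls of hyperbolic space and hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every geodesic ball of three-dimensional hyperbolic space or of the open hemisphere contains a properly embedded free boundary minimal surface of any prescribed genus and any prescribed positive number of boundary components. The area of these surfaces is bounded in terms of the radius alone. The proof replaces eigenvalue maximization, which settles the Euclidean case, by a fixed point argument for a Steklov problem weighted by the square of the potential function.
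\end{abstract}

\section{Introduction}

Two basic questions can be asked about the minimal surfaces of a given space: how to recognize the simplest ones, and which topological types occur at all. In $\SS^3$ the second question was answered by Lawson \cite{Law70}, who embedded every closed orientable surface minimally.

For surfaces with free boundary in a ball of a space form, much is known about the first question. Disks are totally geodesic \cite{Nit85,RS97,FS15}. Embedded annuli in the Euclidean ball and in spherical caps are rotational, by recent work of Parise and Zhu \cite{PZ26}. Without any assumption on the topology there is the following gap theorem, where $A$ is the second fundamental form, $N$ is the unit normal, and $X$ and $\lambda'$ are the conformal vector field and the potential function recalled below.

\begin{thm}[Ambrozio--Nunes \cite{AN}, Li--Xiong \cite{LX}]\label{thmA}
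A compact free boundary minimal surface in a geodesic ball of $\R^3$, $\H^3$ or $\SS^3_+$ which satisfies $|A|^2\langle N,X\rangle^2\leq 2(\lambda')^2$ is a totally geodesic disk or a rotational annulus.
\end{thm}

The second question was posed for the Euclidean ball by Fraser and Li \cite{FL14}. Following the work of Fraser and Schoen \cite{FS16} on the first Steklov eigenvalue, it was solved by maximizing this eigenvalue among symmetric metrics.

\begin{thm}[Karpukhin--Kusner--McGrath--Stern \cite{KKMS}]\label{thmB}
Every compact orientable surface with boundary embeds in the Euclidean unit ball $B^3$ as a free boundary minimal surface of area less than $2\pi$.
\end{thm}

Less is known in the curved balls of Theorem \ref{thmA}. They contain rotational annuli \cite{LX}; see also \cite{MNS} for annuli in convex manifolds and \cite{Cer} for non-rotational immersed annuli in $\H^3$. Lima and Menezes \cite{LM} and Medvedev \cite{Med} found eigenvalue functionals whose critical metrics come from free boundary minimal immersions into spherical caps and hyperbolic balls. In the hyperbolic functional two eigenvalues enter with opposite signs, and we know of no maximization scheme for it. To our knowledge the second question has remained open in both geometries. We answer it here for every radius.

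Let $M^3$ be $\R^3$, $\H^3$ or $\SS^3_+$, of curvature $K=0,-1,1$. As in \cite{LX}, write its metric as
\[
g=dr^2+\lambda(r)^2g_{\SS^2},\qquad 0\le r<R_\infty,
\]
where $\lambda=r,\ \sinh r,\ \sin r$ and $R_\infty=\infty,\ \infty,\ \pi/2$ respectively. Let $X=\lambda\pt_r$ and $B_R=\{r\le R\}$. Our main result is the following.

\begin{thm}\label{thm1}
Let $0<R<R_\infty$, and let $\gamma\geq0$ and $b\geq1$ be integers. Then $B_R\subset M^3$ contains a compact, connected, properly embedded free boundary minimal surface $\Sigma$ of genus $\gamma$ with $b$ boundary components. Moreover,
\begin{enumerate}
\item $\Sigma$ is invariant under the reflections in two orthogonal totally geodesic planes through the center;
\item the length of its boundary satisfies
\[
|\pt\Sigma|\le 4\pi\,\frac{\lambda(R)}{\lambda'(R)}\,\max\{1,\lambda'(R)^2\},
\]
and its area is bounded by a constant depending only on $R$.
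\end{enumerate}
\end{thm}

The proof treats the three geometries together and does not use Theorem \ref{thmB}. Its starting point is that the projective coordinates $y$ of a harmonic map into $M^3$ satisfy $\dv((\lambda')^2\nabla y)=0$. This equation is uniformly elliptic and has no quadratic gradient terms. We look for a quarter of $\Sigma$, parametrized by a conformal polygon, whose coordinates are lowest Steklov eigenfunctions of this equation. The weight, the boundary density and the conformal type of the polygon are all unknown, and we find them simultaneously as a fixed point. The conformal type is confined to a large compact contractible set, and the constraint may leave a nonzero Hopf differential. The sign of this differential is known, however, and we show that this sign prevents the polygon from degenerating. The constraint is therefore inactive and the map is conformal.

Several ingredients come from earlier work. The surfaces are bigraphs of the kind used in \cite{KKMS}, and embeddedness is deduced from nodal domain theorems as in \cite{FS16,KKMS}. The approximation by bounded densities follows Nadirashvili and Sire \cite{NS}. Spectral stability is used to obtain compactness in the spirit of Karpukhin and Stern \cite{KS}, and Lemma \ref{lem-strip} is a one-sided version of the usual neck estimate for harmonic maps \cite{Par}.

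Section \ref{sec2} sets up the polygons and the class of maps. Section \ref{sec3} contains the fixed point argument, and Section \ref{sec4} rules out degeneration. In Section \ref{sec5} we prove embeddedness and finish the proof of Theorem \ref{thm1}.

\section{The projective model and the polygons}\label{sec2}

For $(r,\omega)\in[0,R_\infty)\times\SS^2$ put $y=(\lambda/\lambda')\,\omega\in\R^3$. Then $B_R=\{|y|\le\rho\}$ with $\rho=\lambda(R)/\lambda'(R)$, and
\[
g=w|dy|^2-Kw^2(y\cdot dy)^2,\qquad w=w(y)=(\lambda')^2=\frac1{1+K|y|^2}.
\]
Norms and dot products without a subscript are Euclidean. Let $w_->0$ and $w_+$ be the minimum and maximum of $w$ on $B_R$. A map $y$ from a Riemann surface into $M^3$ is harmonic if and only if
\begin{equation}\label{harm}
\dv\big(w(y)\nabla y\big)=0.
\end{equation}
This is clear for $K=0$. Otherwise the position vector in $\R^4_1$ or $\R^4$ is $(\lambda'y,\lambda')$, and the map is harmonic when the Laplacian of this vector is proportional to it. That is the equation $\lambda'\Delta(\lambda'y)-\lambda'y\,\Delta\lambda'=0$, which is \eqref{harm}.

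We call
\[
H=\{y_3=0\},\qquad V=\{y_2=0\},\qquad S=\{|y|=\rho\}
\]
the \emph{faces}. They are pairwise orthogonal, and their normal directions for $g$ are the Euclidean ones.

The totally geodesic disk settles the case $(\gamma,b)=(0,1)$, which we exclude from now on. Consider the cyclic word
\begin{equation}\label{word}
(VH)^{\gamma+1}(SH)^{q}\ \text{ if } b=2q,\qquad (VH)^{\gamma+1}(SH)^{q-1}S\ \text{ if } b=2q-1,
\end{equation}
and let $n\ge4$ be its length. A \emph{polygon} is the closed unit disk $D$ with $n$ distinct vertices $p_1,\dots,p_n$ in cyclic order on $\pt D$. Its edges $I_j=[p_j,p_{j+1}]$ are labelled by the letters of \eqref{word}. Let $\Gamma_H,\Gamma_V,\Gamma_S$ be the unions of the edges with the respective labels. These three closed sets have no common point.

The space $\T$ of polygons modulo M\"obius transformations is diffeomorphic to $\R^{n-3}$. A \emph{half-plane chart} is a M\"obius identification of $D$ with $\{\operatorname{Im}z\ge0\}\cup\{\infty\}$ in which $\infty$ is not a vertex. Define $\Pi:\T\to(0,\infty)$ by
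\begin{equation}\label{Pi}
\Pi=\sum\int_{I_i}\!\int_{I_j}\frac{|dz|\,|dz'|}{|z-z'|^2}
=\sum\log\frac{|p_i-p_j|\,|p_{i+1}-p_{j+1}|}{|p_{i+1}-p_j|\,|p_i-p_{j+1}|},
\end{equation}
where the sums run over the unordered pairs of non-adjacent edges.

\begin{lem}\label{lem-Pi}
\begin{enumerate}
\item[(a)] Suppose that in a half-plane chart at least two vertices lie in $[-\varepsilon,\varepsilon]$, and that the others, at least two in number, lie outside $[-L\varepsilon,L\varepsilon]$, $L\ge2$. Move only the first group. The derivative of $\Pi$ is $-1+O(1/L)$ under the dilation $p\mapsto e^tp$, and $O(1/L)$ under the translation $p\mapsto p+t\varepsilon$.
\item[(b)] For large $\Lambda$, the set $\T_\Lambda=\{\Pi\le\Lambda\}$ is a compact manifold with boundary and a retract of $\T$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $e_j=1$ if $p_j$ is in the first group and $e_j=0$ otherwise. The derivative of $\log|p_i-p_j|$ is $e_ie_j+O(1/L)$ under the dilation and $O(1/L)$ under the translation. So a term of \eqref{Pi} contributes $(e_i-e_{i+1})(e_j-e_{j+1})+O(1/L)$ to the first derivative. The product is $-1$ for the two edges that join the groups, and $0$ for every other pair. This proves (a).

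Take a divergent sequence in $\T$ and normalize three vertices. Along a subsequence some vertices collide, so the situation of (a) arises with $L\to\infty$. The term of \eqref{Pi} given by the two joining edges tends to infinity, and $d\Pi\neq0$ by (a). Thus $\Pi$ is proper and has no large critical values. Its gradient flow gives the retraction.
\end{proof}

A \emph{test field} is a bounded map $Y\in H^1(D,\R^3)$ with $Y_2=0$ on $\Gamma_V$ and $Y_3=0$ on $\Gamma_H$. For a nonnegative integrable density $\mu$ on $\Gamma_S$ and $w=w(y)$ we consider the conditions
\begin{equation}\label{weak}
\int_Dw\,\nabla y\cdot\nabla Y=\int_{\Gamma_S}y\cdot Y\,\mu\quad\text{for every test field }Y,
\end{equation}
\begin{equation}\label{spec}
\int_{\Gamma_S}f^2\mu\le\int_Dw|\nabla f|^2\quad\text{if } f|_{\Gamma_V}=0,\ \text{ or } f|_{\Gamma_H}=0,\ \text{ or }\int f\mu=0.
\end{equation}
A nonconstant continuous $H^1$ map $y:D\to B_R$ is \emph{admissible} if it is smooth away from the vertices, sends each edge into the face of the same name, has $y_2,y_3\ge0$, and satisfies \eqref{weak} and \eqref{spec} for some $\mu$. Such a map is harmonic and meets the faces orthogonally. Testing \eqref{weak} with $y$ and with $(1,0,0)$ gives
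\begin{equation}\label{mass}
\int_Dw|\nabla y|^2=\rho^2\int\mu\le 2\pi\rho^2w_+,\qquad \int y_1\,\mu=0.
\end{equation}
The inequality is Hersch's \cite{Her}: arrange $\int z\,\mu=0$ by a M\"obius transformation, and apply \eqref{spec} to the coordinates of the disk.

The next estimate will be used several times.

\begin{lem}\label{lem-cacc}
Let $y\in H^1(D,B_R)$ be a test field satisfying \eqref{weak} and \eqref{spec}. Let $\chi$ be a Lipschitz function whose support misses one of $\Gamma_H,\Gamma_V,\Gamma_S$. Let $\bar y$ be a bounded $H^1$ map which, on the support of $\chi$, sends each edge into its face. Then $v=y-\bar y$ satisfies
\begin{equation}\label{half}
\int w\,\nabla y\cdot\nabla(\chi^2v)\le\frac12\int w|\nabla(\chi v)|^2.
\end{equation}
If $\bar y$ is constant, then
\begin{equation}\label{cacc}
\int w|\nabla(\chi v)|^2\le2\int w|\nabla\chi|^2|v|^2.
\end{equation}
\end{lem}
\begin{proof}
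On $\Gamma_S\cap\operatorname{supp}\chi$ we have $2y\cdot v=|v|^2+|y|^2-\rho^2\le|v|^2$. So by \eqref{weak} the left side of \eqref{half} is at most $\frac12\int|\chi v|^2\mu$. Either this vanishes, or \eqref{spec} applies to each component of $\chi v$. For constant $\bar y$ the left side of \eqref{half} equals $\int w(|\nabla(\chi v)|^2-|\nabla\chi|^2|v|^2)$.
\end{proof}

Let $E=\int|\nabla y|_g^2$ denote the energy. For an admissible map, the Hopf differential $\varphi\,dz^2=g(y_z,y_z)\,dz^2$ is holomorphic, integrable, and real along the edges. It therefore extends to the Riemann sphere with at most simple poles at the vertices. Let $Z$ be a smooth vector field on $D$, tangent to $\pt D$, with flow $\psi_t$. In a half-plane chart, Stokes' theorem gives
\begin{equation}\label{dE}
\frac{d}{dt}\Big|_{t=0}E(y\circ\psi_t^{-1})=-8\operatorname{Re}\int\varphi\,Z_{\bar z}=4\pi\sum_jZ(p_j)\res_{p_j}\varphi.
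\end{equation}
This defines a cotangent vector $dE$ to $\T$, which vanishes exactly when $y$ is weakly conformal. On a half-annulus centered at $0$ and free of vertices, write $z=e^{s+i\theta}$ and put
\[
h=\int_0^\pi\big(|y_s|_g^2-|y_\theta|_g^2\big)\,d\theta.
\]
If $c_1,c_2$ are the coefficients of $z^{-1},z^{-2}$ in the Laurent series of $\varphi$ there, then $h=4\pi c_2$ is independent of $s$. By \eqref{dE}, $h$ is the value of $dE$ on the dilation of the inner vertices, and $4\pi c_1$ is its value on their translation at unit speed.

\section{Existence of admissible maps}\label{sec3}

In this section we fix a large $\Lambda$ and prove the following.

\begin{prop}\label{prop1}
There are $\tau\in\T_\Lambda$, an admissible map $y$ on the polygon $\tau$, and $\delta\ge0$ such that
\begin{equation}\label{kkt}
dE=\delta\,d\Pi,
\end{equation}
and $\delta=0$ unless $\Pi(\tau)=\Lambda$.
\end{prop}

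Identify $\T$ with $\R^{n-3}$. By a smooth family of diffeomorphisms we regard each $\tau$ as a conformal structure on one fixed polygon. The energy of a map then becomes a function $E(\tau,y)$, smooth in $\tau$. For admissible $y$ its differential in $\tau$ is $dE$.

For large $m$ let
\[
\mathcal P_m=\Big\{\mu\in L^\infty(\Gamma_S):0\le\mu\le m,\ \int\mu=1\Big\},
\]
with the weak-$*$ topology. Given $\tau\in\T_\Lambda$, $\mu\in\mathcal P_m$ and a continuous function $w:D\to[w_-,w_+]$, consider the quotient $\int w|\nabla f|^2/\int f^2\mu$. Let $\sigma_1,\sigma_2,\sigma_3$ be its minima under the respective constraints $\int f\mu=0$, $f|_{\Gamma_V}=0$ and $f|_{\Gamma_H}=0$, and put $\sigma=\min\sigma_i$.

The $\sigma_i$ are positive and depend continuously on $(\tau,\mu,w)$. Let $f_i$ be eigenfunctions with $\int f_i^2\mu=1$. By the De Giorgi--Nash--Moser estimates for mixed boundary conditions, they are bounded in some $C^\alpha(D)$ by a constant depending only on $m$, $\Lambda$ and $w_\pm$. The eigenvalues $\sigma_2,\sigma_3$ are simple, and we take $f_2,f_3$ positive in the interior.

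\begin{lem}\label{lem-simple}
If $\sigma_1=\sigma$, then $\sigma_1$ is simple. Each of the sets $\{f_1>0\}$ and $\{f_1<0\}$ is then connected and meets all of $\Gamma_H,\Gamma_V,\Gamma_S$.
\end{lem}
\begin{proof}
Let $f$ be any eigenfunction for $\sigma_1$. Unique continuation holds for $\dv(w\nabla f)=0$ in the plane \cite{AM}, so Courant's argument shows that $\{f>0\}$ and $\{f<0\}$ are connected. Both meet $\Gamma_S$, since $\int f\mu=0$. The functions $f^+$ and $f^-$ have quotient $\sigma_1\le\sigma_2$. If one of them vanished on $\Gamma_V$, it would be a multiple of $f_2$, which is impossible. The same holds for $\Gamma_H$.

The $V$-edges lie in one arc of $\pt D$ and the $S$-edges in the complementary arc. Two disjoint connected open subsets of $D$ cannot alternate on $\pt D$. Hence along the first arc either all points of $\Gamma_V\cap\{f>0\}$ precede all points of $\Gamma_V\cap\{f<0\}$, or the reverse holds. This alternative is locally constant in $f\ne0$ and is reversed by $f\mapsto-f$. So the eigenspace is a line.
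\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
\emph{Step 1: a fixed point.} Let $\mathcal W$ be the set of functions $w:D\to[w_-,w_+]$ with $\|w\|_{C^\alpha}\le C_m$, with the uniform topology. Choose a continuous function $\eta:\T_\Lambda\times\mathcal P_m\times\mathcal W\to[0,1]$ which equals $1$ where $\sigma_1=\sigma$ and is supported where $\sigma_1$ is simple. For $t$ in the simplex $\triangle=\{t_i\ge0,\ t_1+t_2+t_3=1\}$ set
\[
\hat y=\big(\sqrt{t_1}\,\eta f_1,\ \sqrt{t_2}\,f_2,\ \sqrt{t_3}\,f_3\big),\qquad y=\frac{\rho\,\hat y}{\max\{1,\max_D|\hat y|\}}.
\]
Up to the sign of $y_1$, which plays no role below, $y$ depends continuously on $(\tau,\mu,w,t)$ in $H^1\cap C^0$. Its $C^\alpha$ bound does not involve $C_m$, so we can choose $C_m$ such that $w(y)\in\mathcal W$ always.

Assign to $(\tau,\mu,w,t)$ the set of all $(\tau',\mu',w',t')$ such that
\begin{itemize}
\item $\tau'$ is the point of $\T_\Lambda$ nearest to $\tau+\epsilon\nabla_\tau E(\tau,y)$;
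\item $\mu'$ minimizes $\int|y|^2\mu'$ over $\mathcal P_m$;
\item $w'=w(y)$;
\item $t'$ minimizes $\sum t_i'\sigma_i$ over $\triangle$.
\end{itemize}
Here $\epsilon>0$ is so small that the nearest point is always unique. This correspondence has closed graph and nonempty convex values. By Lemma \ref{lem-Pi}(b) we may precompose it with a retraction of a large ball onto $\T_\Lambda$, and its domain is then compact and convex. The Kakutani--Fan--Glicksberg theorem \cite{Gli} gives a fixed point.

At the fixed point $t_i=0$ unless $\sigma_i=\sigma$. Hence $\int|\hat y|^2\mu=1$ and $\max|y|=\rho$. Since $w=w(y)$, the map $y_m=y$ satisfies \eqref{weak} and \eqref{spec} with the density $\mu_m=\sigma\mu$. The condition on $\tau'$ gives $\nabla_\tau E=\delta\nabla\Pi$ with $\delta$ as in the proposition.

The condition on $\mu'$ gives a number $c\geq0$ such that $\mu=0$ where $|y|>c$ and $\mu=m$ where $|y|<c$. Testing \eqref{weak} with $(|y|^2-c^2)^+y$ shows that $(|y|^2-c^2)^+$ is constant. It vanishes where $\mu>0$, so $c\ge\rho$. Consequently
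\begin{equation}\label{almost}
|y_m|=\rho\ \text{ on }\Gamma_S\text{ outside a set of length at most }1/m.
\end{equation}

\emph{Step 2: the limit $m\to\infty$.} As in \eqref{mass}, $\int\mu_m\le2\pi w_+$ and the energies are bounded. Along a subsequence $\tau_m\to\tau$, and $y_m\to y$ weakly in $H^1$ and almost everywhere. By \eqref{almost}, $y$ sends every edge into its face.

Apply \eqref{half} to $y_m$ with $\bar y=y$, and write $v_m=y_m-y$ and $w_m=w(y_m)$. Since $w_m\nabla y\to w\nabla y$ in $L^2$ and $v_m\rightharpoonup0$, the left side is $\int w_m|\nabla(\chi v_m)|^2+o(1)$. Hence $\chi v_m\to0$ in $H^1$. Every point has a neighborhood missing one of $\Gamma_H,\Gamma_V,\Gamma_S$, so $y_m\to y$ strongly in $H^1$. For the same reason \eqref{spec} gives
\begin{equation}\label{vm}
\int|v_m|^2\mu_m\le C\|v_m\|_{H^1}^2\to0.
\end{equation}

Suppose that $y$ is constant. It lies on all three faces, so we may assume $y=(\rho,0,0)$. For large $m$ the first component of $y_m$ is then a nonzero multiple of $f_1$. By Lemma \ref{lem-simple} it is negative on a path meeting $\Gamma_H$, $\Gamma_V$ and $\Gamma_S$. Such paths have diameter, and hence capacity, bounded below. This contradicts the convergence in $H^1$, so $y$ is not constant.

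Inequality \eqref{cacc} passes to $y$. Apply it on a small disk centered in the interior, on an edge, or at a vertex. As the faces are transversal, the Poincar\'e and trace inequalities provide a constant $\bar y$ on the faces involved for which the right side is at most $C$ times the energy on the surrounding annulus. Hole filling then shows that $y$ is H\"older continuous on $D$.

If $Y$ is a test field with $y\cdot Y=0$ on $\Gamma_S$, then \eqref{weak} for $y_m$ and \eqref{vm} give $\int w\nabla y\cdot\nabla Y=0$. Thus $y$ is a continuous weakly harmonic map with free boundary conditions, and it is smooth away from the vertices \cite{Sch}. On the $S$-edges we have $w\,\pt_\nu y=\mu y$ for some function $\mu$, where $\nu$ is the outer normal. The identity
\[
\int f|y_m|^2\mu_m=\int w_m\nabla y_m\cdot\nabla(fy_m)
\]
and \eqref{vm} show that $\mu_m\to\mu$ as measures. No mass is lost at the vertices, because they have zero capacity. So \eqref{weak} holds. Inequality \eqref{spec} passes to the limit for smooth $f$, and then for all $f\in H^1$ by density. Finally \eqref{kkt} passes to the limit by strong convergence.
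\end{proof}

\section{The polygons do not degenerate}\label{sec4}

By Lemma \ref{lem-Pi}(a), condition \eqref{kkt} forces $h\le0$ on long half-annuli. We first show that this inequality controls the oscillation of the map.

\begin{lem}\label{lem-strip}
There is $\epsilon_0>0$ with the following property. Let $y:[0,9]\times[0,\pi]\to B_R$ be a smooth harmonic map of energy at most $\epsilon_0$ which sends each long side into a face and meets that face orthogonally. Let $E_1,E_2,E_3$ be its energies on the three consecutive pieces of length $3$. If $h\le0$, then $E_2\le\frac14(E_1+E_3)$.
\end{lem}
\begin{proof}
Otherwise take counterexamples with energy tending to zero, and dilate the target by $E_2^{-1/2}$ about a nearby point of the faces involved. The small energy estimates for harmonic maps with free boundary \cite{Sch,JLZ} give a subsequence converging smoothly away from the short sides. The limit is a harmonic map into Euclidean space with $E_2=1$, $E_1+E_3\le4$ and $h\le0$.

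The two limiting faces are planes which are equal or orthogonal. In suitable orthonormal coordinates each component of the limit therefore satisfies a homogeneous Dirichlet or Neumann condition on each long side. By separation of variables, its energy on the cross-section at $s$ is $e_0+e(s)$. Here $e_0$ is a constant coming from the part independent of $\theta$, and
\[
e(s)=\sum_{k\ge1}\big(a_ke^{ks}+b_ke^{-ks}\big),\qquad a_k,b_k\ge0.
\]
Since $h\le0$, we have $e_0+e(s)\le2\int|y_\theta|^2d\theta\le2e(s)$. Hence $E_2\le2e^{-3}(E_1+E_3)<1$, a contradiction.
\end{proof}

\begin{lem}\label{lem-osc}
Let $y$ be admissible and satisfy \eqref{kkt} with $\delta\ge0$. In a half-plane chart let $U$ be a half-disk centered on the real axis, and let $U'$ be the concentric half-disk with a quarter of its radius. Suppose that at least two vertices lie outside $U$ and that $E(y;U)\le\epsilon_0$. Then
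\[
\osc_{U'}y\le C\,E(y;U)^{1/2},
\]
where $C$ depends only on $n$ and $R$.
\end{lem}
\begin{proof}
Let $U$ have radius $1$ and center $0$. Let $p$ be a vertex with $|p|\le\frac12$, and let $E_j$ be the energy on $\{\frac12e^{-3j-3}\le|z-p|\le\frac12e^{-3j}\}$, $j\ge0$. Fix $L$ so large that the first derivative in Lemma \ref{lem-Pi}(a) is negative.

For all but $C(n)$ indices $j$, the three half-annuli $j-1,j,j+1$ lie in a half-annulus about $p$ of ratio at least $L$ which is free of vertices. If $p$ is the only inner vertex, then $h=0$ there by \eqref{dE}. Otherwise $h\le0$ by \eqref{kkt} and Lemma \ref{lem-Pi}(a). In both cases Lemma \ref{lem-strip} gives $E_j\le\frac14(E_{j-1}+E_{j+1})$. So $E_j$ decays geometrically with the distance from $j$ to the exceptional indices, and $\sum_jE_j^{1/2}\le CE(y;U)^{1/2}$. By the interior gradient estimate, the same bound holds for the length of the image of the segment from $p$ to $p+i/4$.

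Now let $x$ be real with $|x|\le\frac14$. Let $d$ be the smaller of $\frac14$ and the distance from $x$ to the nearest vertex $p$. The same argument, with $h=0$, bounds the length of the image of the segment from $x$ to $x+id$. If $d<\frac14$, then at each height between $d$ and $\frac14$ the interior estimate compares the values of $y$ above $x$ and above $p$. It also bounds the oscillation at height $\frac14$. The lemma follows.
\end{proof}

\begin{prop}\label{prop2}
The polygons which carry an admissible map satisfying \eqref{kkt} for some $\delta\ge0$ lie in a compact subset of $\T$.
\end{prop}
\begin{proof}
Suppose that $(\tau_m,y_m,\mu_m,\delta_m)$ is such a sequence and that $\tau_m$ diverges. We pass to subsequences freely.

\emph{Step 1: a uniform limit.} If $\int\mu_m\to0$, represent $\tau_m$ on $D$ with three fixed vertices. Otherwise assume that $\int\mu_m$ is bounded below, and choose the representative with $\int z\,\mu_m=0$. In both cases the vertices converge, and $\mu_m$ converges to a measure $\mu$. An edge whose length does not tend to zero converges to a closed arc, which we call a \emph{limit edge}.

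In the second case $\mu$ has no atoms. It cannot be a single atom, by the normalization. If it had an atom and further mass, logarithmic cutoffs would give two functions with disjoint supports, each satisfying $\int f^2\mu_m>\int w_m|\nabla f|^2$ for large $m$. A combination with mean zero would then violate \eqref{spec}.

Still in the second case, each letter labels some limit edge. For $S$ this holds because $\mu$ is nonzero and has no atoms. If it failed for $H$ or $V$, we would apply \eqref{spec} to functions of small energy which vanish near the limits of the vertices and equal $1$ outside a small neighborhood of them. This would give $\mu=0$.

So in both cases the vertices have at least three distinct limits and $\mu$ has no atoms. Testing \eqref{weak} with $\chi^2y_m$ gives
\[
\int\chi^2|\nabla y_m|^2\le C\int\chi^2\mu_m+C\int|\nabla\chi|^2.
\]
With logarithmic cutoffs, this shows that the energy does not concentrate at any point. By Lemma \ref{lem-osc} and interior estimates, $y_m$ converges uniformly on $D$ to a map $y$, and smoothly away from the limits of the vertices.

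A constant limit would equal $(\pm\rho,0,0)$, contradicting the last identity in \eqref{mass}. So $y$ is not constant, and by \eqref{mass} we are in the second case.

\emph{Step 2: the limit is conformal.} Since $\tau_m$ diverges, at least two vertices converge to the same point $z_0$. We call the vertices converging to $z_0$ the \emph{cluster}. It is surrounded by half-annuli of ratio $L_m\to\infty$, on which
\begin{equation}\label{hdelta}
h=-\delta_m(1+o(1)).
\end{equation}
As $|h|\log L_m\le E(y_m)\le C$, we get $\delta_m\to0$. By \eqref{Pi}, \eqref{dE} and \eqref{kkt}, in a half-plane chart $4\pi\varphi_m$ is $\delta_m$ times a sum of boundedly many terms $\pm(z-p_i)^{-1}(z-p_j)^{-1}$. So $\varphi_m\to0$ in the interior, and $y$ is weakly conformal.

It follows that $y_3\not\equiv0$. Otherwise $\pt_\nu y=0$ along a limit $H$-edge, so $\nabla y=0$ there by conformality, and $y$ would be constant. Likewise $y_2\not\equiv0$.

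Near a boundary point lying on no limit $H$-edge, the even reflection of $y_3$ is a nonnegative supersolution of $\dv(w\nabla\,\cdot\,)=0$. Here isolated points are removable, as they have zero capacity. Hence $y_3>0$ at such a point. In the same way $y_2>0$ off the limit $V$-edges. Since $\dv(w\nabla|y|^2)=2w|\nabla y|^2$, the strong maximum principle also gives $|y|<\rho$ off the limit $S$-edges.

Now take any letter labelling an edge with an endpoint in the cluster. By uniform convergence, $y(z_0)$ lies on the corresponding face. So this letter labels one of the two limit edges at $z_0$. At least two letters occur in this way. Therefore exactly two occur, they alternate along the cluster, and the two limit edges at $z_0$ have different labels. The word \eqref{word} has at most one vertex between $V$ and $S$, so the two letters are $H,V$ or $H,S$.

\emph{Step 3: coordinates near the cluster.} Take a fixed half-plane chart about $z_0$, and translate it so that the extreme vertices of the cluster are $\pm\varepsilon$, where $\varepsilon=\varepsilon_m\to0$. We drop the index $m$, and let $\bar y$ be the value of the map at the vertex $\varepsilon$. For the letters $H,V$ put
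\[
a=w,\qquad \xi=y_1-\bar y_1,\qquad u=y_3,\qquad v=y_2.
\]
For the letters $H,S$, the function $y_2$ is bounded below near $z_0$, and we put
\[
a=wy_2^2,\qquad \xi=\frac{y_1}{y_2}-\frac{\bar y_1}{\bar y_2},\qquad u=\frac{y_3}{y_2},\qquad v=\frac{\rho^2-y\cdot\bar y}{y_2}.
\]
In both cases $(\xi,u,v)$ are smooth coordinates on $M^3$ centered at $\bar y$. As functions on a fixed half-disk they have the following properties.
\begin{itemize}
\item They solve $\dv(a\nabla\,\cdot\,)=0$, and the coefficients $a$ are equicontinuous and bounded below.
\item $\xi$ satisfies the Neumann condition on all edges.
\item $u\ge0$ vanishes on the $H$-edges and satisfies the Neumann condition on the others.
\item $v\ge0$ satisfies the Neumann condition on the $H$-edges, and $v\le C(\xi^2+u^2)$ on the others.
\end{itemize}
For the last inequality, note that $\rho^2-y\cdot\bar y=\frac12|y-\bar y|^2$ on $S$. By reflection and the H\"older estimate for continuous coefficients,
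\begin{equation}\label{xi}
|\xi(z)|\le C|z-\varepsilon|^{9/10}.
\end{equation}

At any small scale $\ell$, the function $u(\ell z)/u(i\ell)$ is locally bounded up to the real axis, uniformly in $m$ and $\ell$. Indeed, Harnack's inequality bounds it by a power of $1/\operatorname{Im}z$, and hence in $L^p_{\rm loc}$ for some $p>0$. Its even reflection is a subsolution, so the local maximum principle applies.

If $\ell\to0$ and $\varepsilon/\ell\to0$, any limit of these functions is positive, harmonic and locally bounded. It vanishes on one half-axis and satisfies the Neumann condition on the other, so it is homogeneous of degree $\frac12$. Thus $u(2i\ell)/u(i\ell)\to\sqrt2$ in this range of scales. We iterate this from a fixed scale, where $u$ is bounded below by Step 2, and use Harnack's inequality at the last few scales. For large $m$ we obtain
\begin{equation}\label{kappa}
\kappa:=u(i\varepsilon)+v(i\varepsilon)\ge\varepsilon^{3/4}.
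\end{equation}
Also $\kappa\to0$ by equicontinuity.

\emph{Step 4: the blow-up.} Consider $\kappa^{-1}(\xi,u,v)(\varepsilon z)$ on bounded sets. The first component tends to zero by \eqref{xi} and \eqref{kappa}, and the second is bounded. The third tends to zero on the edges not labelled $H$. Subtracting its maximum on those edges and taking the positive part, we see as in Step 3 that it is bounded too.

By \eqref{cacc} with logarithmic cutoffs, the rescaled energies are locally bounded and do not concentrate. By Lemma \ref{lem-osc}, the rescaled maps converge locally uniformly up to the real axis. We write the limit as $(0,u,v)$.

The functions $u,v\ge0$ are harmonic and not both zero. They both vanish at every limit of rescaled vertices, in particular at $\pm1$. On each complementary interval one of them vanishes and the other satisfies the Neumann condition. Let $x_1<\dots<x_{2k+1}$ be the points at which they exchange roles. Their number is odd by Step 2. The $u$- and $v$-directions are $g$-orthogonal, by the reflection in $H$. After multiplying $u$ and $v$ by positive constants, the limiting Hopf differential is therefore $\varphi_\infty=u_z^2+v_z^2$.

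The situation is now symmetric in $u$ and $v$, so assume that $u$ has the Neumann condition on $(x_{2k+1},\infty)$. The function $u_z^2$ is real on the axis and extends meromorphically, with at most simple poles at the $x_j$. At infinity $u$ expands in half-integer powers of $|z|$, and positivity excludes the powers above $\frac12$. If $u\not\equiv0$, the power $\frac12$ must occur, by the maximum principle. In that case $u_z^2$ is rational and of exact order $z^{-1}$ at infinity. Moreover $u$ has a critical point $a_j$ in each interval $(x_{2j-1},x_{2j})$, since it vanishes at both ends. The same reasoning applies to $v$, with critical points $b_j\in(x_{2j},x_{2j+1})$. Counting degrees, we find
\begin{equation}\label{model}
\varphi_\infty=\frac{\alpha\prod_{j=1}^k(z-a_j)^2-\beta\prod_{j=1}^k(z-b_j)^2}{\prod_{j=1}^{2k+1}(z-x_j)},\qquad\alpha,\beta\ge0,
\end{equation}
where $\alpha=0$ exactly when $u\equiv0$, and $\beta=0$ exactly when $v\equiv0$.

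The rescaled Hopf differentials are holomorphic on larger and larger annuli $\{1<|z|<L_m\}$ and locally bounded in $L^1$. So their Laurent coefficients converge to those of $\varphi_\infty$. By \eqref{kkt} and Lemma \ref{lem-Pi}(a), the coefficients of $z^{-2}$ and $z^{-1}$ are
\[
-\frac{\delta_m}{4\pi\kappa^2}\,(1+o(1))\qquad\text{and}\qquad\frac{\delta_m}{\kappa^2}\,o(1).
\]
The first sequence converges, so $\delta_m/\kappa^2$ is bounded. Hence $\varphi_\infty$ has $c_1=0$ and $c_2\le0$.

By \eqref{model}, $c_1=\alpha-\beta$. So $\alpha=\beta>0$, and neither $u$ nor $v$ is zero. By Hopf's lemma neither function vanishes inside one of its Neumann intervals. Thus $-1$ and $1$ are both among the $x_j$, and $k\ge1$. But then \eqref{model} gives
\[
c_2=2\alpha\sum_{j=1}^k(b_j-a_j)>0,
\]
a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec5}

Choose $\Lambda$ larger than the maximum of $\Pi$ on the compact set of Proposition \ref{prop2}. Then Proposition \ref{prop1} gives an admissible map $y$ with $\delta=0$, that is, a weakly conformal one. As in Step 2 above, $y_2>0$ off $\Gamma_V$, $y_3>0$ off $\Gamma_H$, and $|y|<\rho$ off $\Gamma_S$.

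We also have $y_1\not\equiv0$. Otherwise $y$ would be a proper holomorphic or antiholomorphic map onto a quarter of the disk $\{y_1=0\}$. Its boundary values would run monotonically through the three sides, so any three consecutive letters of \eqref{word} would be distinct. But the word contains $VHV$ or $HSH$.

Let $\Omega$ be the double of $D$ along $\Gamma_V$. By \eqref{word}, $\Omega$ is a disk with $\gamma$ holes. Each hole is bounded by a closed $H$-curve, and the outer boundary $\Gamma$ consists of $b$ arcs labelled $S$ alternating with $b$ arcs labelled $H$. Let $\Sigma$ be the double of $\Omega$ along the parts labelled $H$. It is connected and orientable, has $b$ boundary components, and has Euler characteristic $2(1-\gamma)-b$. So its genus is $\gamma$.

Extend $y$ to $\Sigma$ by reflection in $V$ and $H$. The extension is continuous and weakly harmonic with free boundary on $S$, so it is smooth, also at the vertices \cite{Sch}. It is therefore a branched free boundary minimal immersion. We must show that it is an embedding.

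Put $P=(y_1,y_2):\Omega\to\R^2$. Its components are nonzero and have different parity, so they are linearly independent. Regard $\Omega$ as a subset of the closed disk $\overline\Omega$ obtained by filling in the holes.

\begin{lem}\label{lem-nodal}
Let $\ell=e\cdot P+c$ with $0\neq e\in\R^2$ and $c\ge0$, and suppose that $\ell$ changes sign. Then $\{\ell>0\}$ is connected. A Jordan curve in $\overline\Omega$ which avoids $\{\ell<0\}$ encloses no point of $\{\ell<0\}$.
\end{lem}
\begin{proof}
Let $Q(f)=\int_\Omega w|\nabla f|^2-\int_\Gamma f^2\mu$. Splitting $f$ into its even and odd parts, we see from \eqref{spec} that
\begin{equation}\label{specOmega}
Q(f)\ge0\quad\text{whenever}\quad\int_\Gamma f\mu=0.
\end{equation}
We have $w\,\pt_\nu\ell=\mu(\ell-c)$ on $\pt\Omega$, with $\mu=0$ on the parts labelled $H$. So each component $U$ of $\{\ell>0\}$ satisfies $Q(\ell1_U)=-c\int_{\Gamma\cap U}\ell\mu\le0$. If there were two components, a nonzero combination of the two functions $\ell1_U$ would give equality in \eqref{specOmega}. It would solve the equation and vanish on an open set, which is impossible.

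Every component $U$ of $\{\ell<0\}$ meets $\Gamma$, since otherwise $\int_Uw|\nabla\ell|^2=0$. This gives the second assertion.
\end{proof}

\begin{prop}\label{prop3}
The map $P$ is injective, and it is a local diffeomorphism in the interior of $\Omega$.
\end{prop}
\begin{proof}
Up to sign, every nonconstant affine function $\ell$ of $P$ is of the form in Lemma \ref{lem-nodal}. Such a function cannot have signs $+,-,+,-$ in four consecutive sectors at a point of $\Omega\setminus\Gamma$, nor at four points in cyclic order around a hole. Indeed, join the two positive sectors or points within $\{\ell>0\}$, and close the path through the given point or hole. The resulting Jordan curve would enclose one of the negative sectors or points.

At an interior critical point of $e\cdot P$ there would be four such sectors. So $P$ is a local diffeomorphism in the interior.

Next consider a hole. Along it $\pt_\nu P=0$, and $\pt_\nu y_3\ne0$ by Hopf's lemma. By conformality, $P$ immerses its boundary. Let $\ell$ define the tangent line to the image curve at some point. In a conformal half-plane coordinate $z$ at that point, the leading term of $\ell$ is a nonzero multiple of $\operatorname{Re}z^j$ with $j\ge2$. This gives $j+1$ sectors, so $j=2$. Hence the curve has nonzero curvature, and $P$ has a fold along it, sending a collar to the side opposite to the curvature vector.

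No line is crossed four times by this curve, so it is a simple convex curve, and the collar is sent to its exterior. Extend $P$ over each hole by a homeomorphism onto the enclosed convex region. The extension is a local homeomorphism on the interior of $\overline\Omega$.

Finally consider a zero of $\ell=e\cdot P$ on $\Gamma$. Lemma \ref{lem-nodal} now applies to both $\ell$ and $-\ell$. Since $\ell$ satisfies a homogeneous Robin condition, its leading term is again a multiple of $\operatorname{Re}z^j$, $j\ge1$. At a corner of $\Omega$, $z$ is the square of a conformal coordinate of $\Sigma$. If $j\ge2$, two sectors of the same sign could be joined to enclose the sector between them. So $j=1$.

It follows that $P\ne0$ on $\Gamma$, for at a zero of $P$ we could choose $e$ with $j\ge2$. It also follows that $\ell$ changes sign at each of its zeros on $\Gamma$. It does change sign, because $\int_\Gamma\ell\mu=0$. It does so only twice, because $\{\ell>0\}$ and $\{\ell<0\}$ are connected. Thus each line through the origin is met exactly twice, and is crossed each time. So $\arg P$ is strictly monotone of degree $\pm1$ on $\Gamma$, and $P|_\Gamma$ is injective.

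A continuous map from a closed disk to the plane which is a local homeomorphism in the interior and injective on the boundary is injective, by the degree formula. This proves the proposition.
\end{proof}

The two copies of $\Omega$ in $\Sigma$ are mapped to opposite sides of $H$ and meet $H$ only along their common boundary. So $y$ is injective on $\Sigma$. It is an immersion in the interior of each copy by Proposition \ref{prop3}. It is an immersion along $H$ and along $\pt\Sigma$ by Hopf's lemma, applied to $y_3$ and to $|y|^2$ respectively. Hence $y(\Sigma)$ is a properly embedded free boundary minimal surface with the required topology and symmetries.

It remains to prove the estimates. A radial vector $Y$ has $g$-length $w|Y|$. By conformality, $\mu$ is therefore the induced arclength divided by $\rho$, and $\int_\Gamma\mu=|\pt\Sigma|/(2\rho)$. Embed $\Omega$ conformally in the unit disk, with $\Gamma$ going to the unit circle and $\int_\Gamma z\,\mu=0$. Applying \eqref{specOmega} to the two coordinates gives $|\pt\Sigma|\le4\pi\rho\,w_+$, which is the stated length bound. Since $\dv_\Sigma X=2\lambda'$, we have
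\[
2\sqrt{w_-}\;|\Sigma|\le2\int_\Sigma\lambda'=\lambda(R)\,|\pt\Sigma|,
\]
and this bounds the area. The proof of Theorem \ref{thm1} is complete.

\begin{rem}
For the Euclidean unit ball the area bound is $2\pi$, so the argument also gives a new proof of the existence statement in Theorem \ref{thmB}. It produces one surface for each $(\gamma,b)$ and says nothing about uniqueness. In particular it does not recover the lower bounds of \cite{KKMS} on the number of distinct surfaces of a given topology in the Euclidean ball.
\end{rem}

\end{document}
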